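\documentclass[draftclsnofoot,onecolumn,romanappendices]{IEEEtran}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\mA}{\mathcal{A}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mV}{\mathcal{V}}

\begin{document}
\title{A Cut-Set Characterization of Privately Computable Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Several parties joined by private links wish to evaluate functions of their inputs so that no coalition from a given list learns more than its own inputs and outputs reveal. This is always possible if the coalitions are minorities. For larger coalitions, the computable functions were characterized in 1989 for two parties and for Boolean outputs, and the general case has remained open. We give a necessary and sufficient condition for any number of parties, any finite deterministic functions and any list of coalitions, in the semi-honest model with perfect privacy. The condition is decidable. It is stated through equivalence relations on the inputs on one side of a cut that depend on the inputs fixed on the other side. When it holds, there is a private protocol with zero error and finite expected length. When it fails, no private protocol has error below one half. As consequences, we determine the functions that can be computed privately at a single sink, and we show that every function has a protocol with best possible information-theoretic privacy.
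\end{abstract}

\section{Introduction}

This paper studies private function computation in a complete network. Each of $s$ parties holds an input from a finite alphabet and wants the value of a \emph{target function} of all the inputs. Any two parties share a private link. The parties have independent local randomness and unlimited computing power, and there is no trusted setup. They follow the protocol, but a coalition may afterwards pool what it has seen. The protocol is \emph{private} against that coalition if the pooled data reveal nothing beyond the coalition's own inputs and outputs.

Every function can be computed privately against strict minorities \cite{BGW,CCD}, and more generally when no two coalitions together contain all the parties \cite{HM}. Otherwise even the AND of two bits can be impossible, and it is a basic problem to decide which functions remain computable. Kushilevitz \cite{Kus} and Beaver \cite{Bea} solved it for two parties, and Chor and Kushilevitz \cite{CK} for Boolean functions. Later work treats dense symmetric functions \cite{CS}, three-valued functions \cite{Kre} and networks without private links \cite{KMR}, and shows that the answer depends on the exact size of the coalitions \cite{CGK}. The usual impossibility proof cuts the network in two and applies the two-party criterion. Chor and Ishai \cite{CI} showed that such partition arguments do not give a characterization.

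Two more recent papers isolate special cases. Agarwal, Anand and Prabhakaran \cite{AAP} consider a single output party that has no input. They give an algebraic necessary condition and a stronger sufficient condition, and leave the gap open. Halevi, Ishai, Kushilevitz and Rabin \cite{HIKR} ask for \emph{best possible} privacy, in which minorities learn only the output and other coalitions learn only the function obtained by fixing the honest inputs. They achieve it for certain classes of functions. To our knowledge, both questions have remained open, and no decision procedure was known for the general problem.

Our starting point is an idea of Huang, Tan, Yang and Guang \cite{HTYG}. To repair a cut-set bound on network function computation, they compare the inputs behind a cut while other inputs are held fixed, so that the equivalence relation varies with the fixed values. We attach one such conditional relation to every cut and refine all of them together. The limit of this refinement decides private computability (Theorem~\ref{thm:main} in Section~\ref{sec:general}).

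The main work is to construct the protocols. We build an encoding that reveals, across every cut simultaneously, exactly a prescribed equivalence class (Theorem~\ref{thm:enc}). Encodings of this kind are known when a trusted dealer hands out correlated keys \cite{BGIKMP}. Our keys are cosets in a finite group, chosen so that the parties can generate them without a dealer.

The questions of \cite{AAP} and \cite{HIKR} are answered in Section~\ref{sec:cases}. The limits of our results are discussed in Section~\ref{sec:comments}.

\section{Limits of the Previous Conditions}

We first describe the model, and then explain why the cuts cannot be examined one at a time.

\subsection{Private Protocols}

Let $S=\{1,\dots,s\}$, $s\ge2$, be the set of parties. Party $i$ has an input $x_i$ in a finite nonempty set $\mA_i$. For $I\subseteq S$, write $\mA^I=\prod_{i\in I}\mA_i$ and $x_I=(x_i:i\in I)$. Party $i$ wants to learn $f_i(x)$, where $f_i$ is a function on $\mA^S$. If all the $f_i$ equal $f$, we speak of a \emph{common} target function $f$.

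In a protocol, party $i$ has private coins $\omega_i$, and the coins of different parties are independent. Each step $t=1,2,\dots$ has a fixed sender and a fixed receiver. The message lies in a countable set and is a function of the sender's input, coins and received messages. Silence counts as a message, so by cycling through all pairs of parties we also cover broadcasts and adaptive speaking orders. Each party may declare an output once, at a time determined by its own data. The protocol has \emph{error} $\epsilon$ if, for all $x$ and $i$, party $i$ declares $f_i(x)$ with probability at least $1-\epsilon$. It is \emph{bounded} if it has only finitely many steps.

A \emph{cut} is a nonempty proper subset $I$ of $S$. Throughout, $J$ denotes $S\setminus I$. We think of $I$ as the honest parties and of $J$ as the coalition, and write $x=(a,c)$ with $a\in\mA^I$ and $c\in\mA^J$. The \emph{view} of $J$ consists of the inputs, coins and received messages of its members.

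A \emph{privacy requirement} $R$ assigns to each cut $I$ a set $R_I$ of pairs $(x,y)$ of inputs with $x_J=y_J$. A protocol has \emph{leakage} $\delta$ if, for every $I$, every $(x,y)\in R_I$ and every $t$, the views of $J$ after $t$ steps on $x$ and on $y$ are within total variation distance $\delta$. It is \emph{$R$-private} if it has leakage $0$. The usual notion of privacy against a list of coalitions is obtained by taking
\[
R_I=\{(x,y):\ x_J=y_J,\ f_i(x)=f_i(y)\text{ for all }i\in J\}
\]
when $J$ is on the list, and $R_I=\emptyset$ otherwise. If the list consists of all coalitions of size at most $k$, we say \emph{$k$-private}.

\subsection{Cuts}

Consider the messages that cross the cut $I$, in either direction, during the first $t$ steps. Let $d_I^t(x,y)$ be the total variation distance between their distributions on inputs $x$ and $y$. Then $d_I^t$ satisfies the triangle inequality, and $d_I^t=d_J^t$. The following facts are standard.

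\begin{lemma}\label{lem:cut}
Let $I$ be a cut and $x_J=y_J$.
\begin{enumerate}
\item $d_I^t(x,y)$ equals the distance between the views of $J$ after $t$ steps on $x$ and on $y$.
\item If $I'\supseteq I$ is a cut, then $d_{I'}^t(x,y)\le d_I^t(x,y)$.
\item If the receiver of step $t$ is in $I$, then $d_I^t(x,y)=d_I^{t-1}(x,y)$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
A sequence $\tau$ of crossing messages occurs exactly when each side, fed with its incoming messages in $\tau$, sends its outgoing messages in $\tau$. This is one condition on $(x_I,\omega_I)$ and one on $(x_J,\omega_J)$. Hence the conditional distribution of the view of $J$ given $\tau$ does not depend on $x_I$. Since $\tau$ is also a function of that view, 1) follows. Then 2) holds because the view of $S\setminus I'$ is a function of the view of $J$, and 3) holds because step $t$ does not change the view of $J$.
\end{IEEEproof}

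\subsection{Insufficiency of Single Cuts}

The following are the two extreme cases of the equivalence relation of \cite{HTYG}.

\begin{definition}
Let $f$ be a function on $\mA^S$, let $I$ be a cut, and let $c\in\mA^J$. Two inputs $a,b\in\mA^I$ are \emph{$(I,J,c)$-equivalent} if $f(a,c)=f(b,c)$. They are \emph{$I$-equivalent} if this holds for every $c$.
\end{definition}

We regard both as relations on $\mA^S$:
\begin{align*}
C_I&=\{((a,c),(b,c)):\ a\text{ and }b\text{ are $(I,J,c)$-equivalent}\},\\
D_I&=\{((a,c),(b,c)):\ a\text{ and }b\text{ are $I$-equivalent}\}.
\end{align*}
Both grow with $I$, and $D_I\subseteq C_I$. For a common target function, privacy against $J$ is the requirement $R_I=C_I$. But a message that is sent to $J$ without knowledge of $c$, and that suffices to compute $f$, must reveal the class of $D_I$. A private protocol therefore has to release information gradually, and a message that is safe for one cut may be unsafe for another. Here is an example of the kind found in \cite{CI}.

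\begin{example}\label{ex:pin}
Let $s=3$ and $\mA_i=\{0,1\}$. Let the common target function $f$ take five different values on the five sets
\[
\{010,011\},\quad\{001,101\},\quad\{100,110\},\quad\{000\},\quad\{111\}.
\]
Merge parties $2$ and $3$. The merged party says whether $x_2x_3=01$, in which case $f(x)$ is settled once party $1$'s bit is seen to be irrelevant. Otherwise party $1$ announces $x_1$, and the merged party announces $f(x)$. The transcript is a function of $f(x)$, so this two-party protocol is private. By cyclic symmetry, the same is true for every cut. Nevertheless, we shall see that $f$ has no $2$-private protocol.
\end{example}

\section{General Characterization}\label{sec:general}

From now on, the target functions $f_1,\dots,f_s$ and the requirement $R$ are arbitrary.

\subsection{Equivalence Relations}

\begin{definition}
A \emph{system} $E$ assigns to each cut $I$ an equivalence relation $E_I$ on $\mA^S$ that relates only inputs agreeing on $J$. In other words, it gives a partition of $\mA^I$ for every fixed $c\in\mA^J$. We write $F\subseteq E$ if $F_I\subseteq E_I$ for all $I$. The largest system is denoted by $E^0$.
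\end{definition}

The relation $E_I$ will record the pairs of inputs that $J$ cannot yet distinguish. The next definition describes the most that can be told to one party in such a state.

\begin{definition}[Refinement]\label{def:ref}
For a system $E$ and a party $j$, define the system $F=\Phi_j(E)$ as follows. If $j\in I$, then $F_I=E_I$. The $F_I$ with $j\notin I$ are the smallest equivalence relations such that
\begin{itemize}
\item[(C1)] $R_I\subseteq F_I$;
\item[(C2)] $F_{I'}\subseteq F_I$ for all cuts $I'\subseteq I$; and
\item[(C3)] if $(a,c)\,F_I\,(b,c)$ and $(a,c)\,E_J\,(a,c')$, then $(a,c')\,F_I\,(b,c')$.
\end{itemize}
\end{definition}

These relations are obtained by applying (C1)--(C3), reflexivity, symmetry and transitivity until no new pair appears. Rule (C3) is a form of the corners lemma of \cite{CK}. It says that if $I$ cannot tell $c$ from $c'$, then whatever it hides at $c$ is also hidden at $c'$.

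Call $E$ \emph{admissible} if (C1)--(C3) hold with $F=E$ for every cut. Clearly $E^0$ is admissible.

\begin{lemma}\label{lem:adm}
If $E$ is admissible, then $\Phi_j(E)\subseteq E$ and $\Phi_j(E)$ is admissible.
\end{lemma}
\begin{IEEEproof}
Let $F=\Phi_j(E)$. The inclusion follows from minimality. If $j\notin I$, then $F_J=E_J$, so the three rules for $I$ hold by definition. If $j\in I$, then $F_I=E_I$, and the rules follow from those for $E$ because $F_{I'}\subseteq E_{I'}$ and $F_J\subseteq E_J$.
\end{IEEEproof}

Starting from $E^0$, apply $\Phi_1,\dots,\Phi_s$ cyclically. Put $N=2^s|\mA^S|^2$, which bounds the number of triples $(I,x,y)$. By Lemma~\ref{lem:adm}, the system changes at most $N$ times. We thus reach an admissible system $E^*$ with
\begin{equation}\label{eq:fix}
\Phi_j(E^*)=E^*\quad\text{for all }j\in S.
\end{equation}
It can be computed in time polynomial in $N$.

\subsection{Characterization}

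Our main result is the following theorem, whose proof is given in Appendix~\ref{app:main}.

\begin{theorem}\label{thm:main}
For any target functions $f_1,\dots,f_s$ and any privacy requirement $R$, the following are equivalent.
\begin{enumerate}
\item For each $i$, the function $f_i$ is constant on every class of $E^*_{S\setminus\{i\}}$.
\item There is an $R$-private protocol with error $0$ that ends after a finite expected number of steps.
\item For every $\epsilon>0$, there is a bounded $R$-private protocol with error $\epsilon$.
\item For some $\epsilon<1/2$, there is an $R$-private protocol with error $\epsilon$.
\end{enumerate}
Moreover, if 1) fails, then every protocol with $t$ steps, leakage $\delta$ and error $\epsilon$ satisfies $3^{Nt}\delta\ge1-2\epsilon$.
\end{theorem}

\begin{example}
Return to Example~\ref{ex:pin}, with $2$-privacy. For each $i$, the set $R_{\{i\}}$ contains two inputs that differ exactly in coordinate $i$. In the computation of $\Phi_j(E^0)$, rule (C3) spreads this pair to all values of the other two coordinates, for each $i\ne j$. Rule (C2) and transitivity then give $\Phi_j(E^0)=E^0$. So $E^*=E^0$. As $f$ is not a function of $x_1$ alone, it has no $2$-private protocol with error below $1/2$.
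\end{example}

\subsection{Encoding Without a Dealer}

The protocol behind Theorem~\ref{thm:main} carries out the refinements one after another. To carry out $\Phi_j$, the other parties generate correlated keys, and each sends one message to $j$. We now state the two tools for this.

Let $K\subseteq S$. A family of finite sets $\mV_i$, $i\in K$, is \emph{labelled} if a function $\ell_{il}$ on $\mV_i$ is given for all distinct $i,l\in K$. A tuple $v=(v_i:i\in K)$ is \emph{matched} if
\[
\ell_{il}(v_i)=\ell_{li}(v_l)\quad\text{for all distinct }i,l\in K.
\]

\begin{lemma}\label{lem:sample}
Suppose that a matched tuple exists. In a finite expected number of steps, the parties can draw a uniformly distributed matched tuple $v$, with $v_i$ going to party $i$. Everything that a coalition sees in this process is a function of its own entries of $v$ and of a random variable $Z$ independent of $v$.
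\end{lemma}
\begin{IEEEproof}
In one trial, each $i\in K$ draws $v_i\in\mV_i$ uniformly and sends $\ell_{il}(v_i)$ to each other $l\in K$. It then tells all parties whether the labels it received agree with those it sent. Independent trials are repeated until all labels agree. The accepted tuple is uniform on the matched tuples. It is independent of the variable $Z$ consisting of the number of rejected trials and all draws outside the accepted trial. In the accepted trial, the label that $i$ receives from $l$ is $\ell_{il}(v_i)$, and all announcements are positive.
\end{IEEEproof}

Now let $\mU_i$, $i\in K$, be finite nonempty sets. A \emph{move} is a triple $(I,a,b)$ with $\emptyset\ne I\subseteq K$ and $a,b\in\mU^I$. It applies to a tuple whose entries on $I$ equal one of $a$ and $b$, and it replaces them by the other. Given a set $\mM$ of moves, two tuples in $\mU^I$ are \emph{connected} if one is obtained from the other by a sequence of moves $(I',a',b')\in\mM$ with $I'\subseteq I$.

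\begin{theorem}\label{thm:enc}
For every set $\mM$ of moves, there are labelled finite sets $\mV_i$ having a matched tuple, and encoding functions $h_i$ on $\mV_i\times\mU_i$, $i\in K$, with the following property. Let $v$ be a uniformly distributed matched tuple. For $\emptyset\neq I\subseteq K$ and $a\in\mU^I$, put
\[
g_I(v,a)=\big(v_{K\setminus I},\ (h_i(v_i,a_i):i\in I)\big).
\]
Then $g_I(v,a)$ and $g_I(v,b)$ have the same distribution if $a$ and $b$ are connected, and have disjoint supports otherwise.
\end{theorem}

The proof is given in Appendix~\ref{app:enc}.

\subsection{Special Cases}\label{sec:cases}

The rules that generate $F_I$ use the relations $F_{I'}$ only for $I'\subseteq I$. Applying \eqref{eq:fix} with any $j\notin I$, we obtain the following \emph{minimality property}: the $E^*_{I'}$ with $I'\subseteq I$ are the smallest equivalence relations satisfying (C1)--(C3) with $E=E^*$.

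\subsubsection{Two Parties}
Let $s=2$, and consider $1$-privacy for a common target function $f$. By induction, each system that occurs describes a partition of the table of $f$ into rectangles, the classes being the rows and columns of these rectangles. One refinement splits each rectangle into the finest groups of rows such that no column has the same value in two groups. The other does the same with rows and columns exchanged. Condition 1) says that $f$ is constant on the final rectangles, which is the criterion of \cite{Kus,Bea}.

\subsubsection{Single Sink}
Suppose that one party $\rho$, the sink, has no input and wants $f(x)$, and that all other target functions are constant.

\begin{corollary}\label{cor:sink}
The function $f$ can be computed at the sink $(s-1)$-privately if and only if, for every nonempty $I\subseteq S\setminus\{\rho\}$ and every $c\in\mA^J$, $(I,J,c)$-equivalence coincides with $I$-equivalence.
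\end{corollary}
\begin{IEEEproof}
If $\rho\in I$, then $R_I=E^0_I$ and so $E^*_I=E^0_I$. If $\rho\notin I$, then $R_I=C_I$. Suppose $C_I=D_I$ whenever $\rho\notin I$. These relations satisfy (C1)--(C3), so $E^*_{S\setminus\{\rho\}}=C_{S\setminus\{\rho\}}$ by minimality, and condition 1) holds.

Conversely, suppose $f(a,c)=f(b,c)$ but $f(a,c')\ne f(b,c')$ for some $I$ not containing $\rho$. Since $E^*_J=E^0_J$, rules (C1) and (C3) give $(a,c')\,E^*_I\,(b,c')$. By (C2) this pair lies in $E^*_{S\setminus\{\rho\}}$, and condition 1) fails.
\end{IEEEproof}

It is proved in \cite{AAP} that such a function must be a \emph{commuting permutation system}. This means that, after relabelling, the inputs are permutations of the output alphabet, and $f$ is the image of a base point under their product taken in any order. Every such function satisfies the condition of Corollary~\ref{cor:sink}, since we may apply the permutations of $I$ first and those of $J$ are injective. The necessary condition of \cite{AAP} is therefore sufficient.

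\subsubsection{Best Possible Privacy}
For a common target function $f$, let $R_I=C_I$ if $|J|<s/2$, and $R_I=D_I$ otherwise. Thus a minority learns only the output, and any other coalition learns only the function $f(x_I,\cdot)$. This is the requirement of \cite{HIKR}, with the output given to all parties.

\begin{corollary}
Every function $f$ has an $R$-private protocol with error $0$ and finite expected length for this requirement.
\end{corollary}
\begin{IEEEproof}
The relations $D_I$ satisfy (C2) and (C3) for every $E$. By minimality, $E^*_I=D_I$ whenever $|I|\le s/2$. If $|I|>s/2$, then $E^*_J=D_J$. Replacing $c$ by a $J$-equivalent $c'$ does not change $f$, so $C_I$ satisfies (C3) with $E=E^*$. Also $R$ satisfies (C2), because $D_{I'}\subseteq C_{I'}\subseteq C_I$ for $I'\subseteq I$. Hence $E^*=R$ by minimality, and $f$ is constant on its classes.
\end{IEEEproof}

\section{Further Comments}\label{sec:comments}

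Theorem~\ref{thm:main} concerns feasibility. Although its condition is easy to test, the groups used in the protocol are very large, and we make no claim about communication cost. The theorem does not address parties that deviate from the protocol, or randomized target functions.

Two finer questions remain. First, our protocols have either zero error and finite expected length, or bounded length and arbitrarily small error. Privacy is perfect in both cases. We do not know whether zero error and bounded length can always be achieved together. Second, the last assertion of Theorem~\ref{thm:main} extends the characterization to protocols with leakage $\delta\to0$ and $o(\log(1/\delta))$ steps. It does not cover longer protocols with positive leakage.

\appendices

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

We prove one lemma for each direction. The first shows that a private protocol never separates a pair in $E^*$.

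\begin{lemma}\label{lem:conv}
In a protocol with leakage $\delta$, we have $d_I^t(x,y)\le3^{Nt}\delta$ for all $t$, all cuts $I$ and all $(x,y)\in E_I^*$.
\end{lemma}
\begin{IEEEproof}
Let $\delta_t$ be the maximum of $d^t_I(x,y)$ over all $I$ and all $(x,y)\in E_I^*$. Then $\delta_0=0$. Put $\mu=\max\{\delta,\delta_{t-1}\}$. It suffices to show that $\delta_t\le3^N\mu$.

Let $j$ be the receiver of step $t$. By part 3) of Lemma~\ref{lem:cut},
\begin{equation}\label{eq:old}
d_I^t(x,y)\le\mu\quad\text{if }j\in I\text{ and }(x,y)\in E_I^*.
\end{equation}
By \eqref{eq:fix}, the triples $(I,x,y)$ with $j\notin I$ and $(x,y)\in E_I^*$ can be listed so that each follows from earlier ones by one of the rules that generate $\Phi_j(E^*)$. There are at most $N$ of them. We show by induction that the $n$th triple has $d^t_I(x,y)\le3^n\mu$.

For reflexivity, symmetry and transitivity this is immediate. For (C1) it follows from the leakage bound and part 1) of Lemma~\ref{lem:cut}, and for (C2) from part 2) of that lemma. For (C3), the premises are $(a,c)\,E^*_I\,(b,c)$, which is listed earlier, and $(a,c)\,E^*_J\,(a,c')$. Since $E^*$ is admissible, rule (C3) for the cut $J$ also gives $(b,c)\,E_J^*\,(b,c')$. Using $d_I^t=d_J^t$, and \eqref{eq:old} for the cut $J$, which contains $j$, we get
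\begin{align*}
d_I^t\big((a,c'),(b,c')\big)
&\le d_J^t\big((a,c'),(a,c)\big)+d_I^t\big((a,c),(b,c)\big)+d_J^t\big((b,c),(b,c')\big)\\
&\le \mu+3^{n-1}\mu+\mu\le3^n\mu.
\end{align*}
This completes the induction.
\end{IEEEproof}

For the other direction, we describe the data held by the parties between two refinements. A \emph{stage} consists of labelled finite sets $\mU_i$ and maps $\xi_i:\mU_i\to\mA_i$ for $i\in S$, together with a random tuple $u\in\mU^S$ for each input $x$, such that $\xi_i(u_i)=x_i$ for all $i$. We call $u_i$ the \emph{state} of party $i$, and write $\xi(u)=(\xi_i(u_i):i\in S)$. Let $\Omega$ be the set of tuples that have positive probability for some input. The stage \emph{realizes} a system $E$ if
\begin{itemize}
\item[(a)] $\Omega$ is the set of all matched tuples;
\item[(b)] for every cut $I$ and $(x,y)\in E_I$, the tuple $u_J$ has the same distribution on $x$ and on $y$; and
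\item[(c)] for every cut $I$, if $u,u'\in\Omega$ and $u_J=u'_J$, then $\xi(u)\,E_I\,\xi(u')$.
\end{itemize}
The initial stage, with $u_i=x_i$ and constant labels, realizes $E^0$.

\begin{lemma}\label{lem:step}
Suppose that a stage realizes an admissible system $E$, and let $j\in S$. The parties can pass to a stage realizing $F=\Phi_j(E)$ by one use of Lemma~\ref{lem:sample}, followed by one message from each other party to $j$. The new state of each party consists of its old state together with the key it drew or the messages it received.
\end{lemma}
\begin{IEEEproof}
Put $K=S\setminus\{j\}$. Let $\mM$ consist of all $(I,a,b)$ with $\emptyset\ne I\subseteq K$ and $a,b\in\mU^I$ for which some $c\in\mU^J$ satisfies
\begin{equation}\label{eq:move}
(a,c)\in\Omega,\qquad(b,c)\in\Omega,\qquad\xi(a,c)\,F_I\,\xi(b,c).
\end{equation}
This condition is symmetric in $a$ and $b$. We claim that
\begin{equation}\label{eq:context}
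(I,a,b)\in\mM,\ (a,c')\in\Omega\quad\Longrightarrow\quad(b,c')\in\Omega\ \text{ and }\ \xi(a,c')\,F_I\,\xi(b,c').
\end{equation}
Take $c$ as in \eqref{eq:move}. The labels of $(b,c')$ agree within $I$ and within $J$, because $(b,c)$ and $(a,c')$ are matched. For $i\in I$ and $l\in J$,
\[
\ell_{il}(b_i)=\ell_{li}(c_l)=\ell_{il}(a_i)=\ell_{li}(c'_l).
\]
So $(b,c')\in\Omega$ by (a). Property (c) for the cut $J$ gives $\xi(a,c)\,E_J\,\xi(a,c')$. Rule (C3) now proves \eqref{eq:context}.

Apply Theorem~\ref{thm:enc} to $\mM$. The parties in $K$ draw $v$ by Lemma~\ref{lem:sample}, using fresh coins, so that $v$ is independent of $u$. Each $i\in K$ sends $m_i=h_i(v_i,u_i)$ to $j$. The new states are
\[
\tilde u_i=(u_i,v_i)\quad(i\in K),\qquad\tilde u_j=\big(u_j,(m_i:i\in K)\big).
\]
Between two parties of $K$, the new label is the old label together with the label of the key. Between $i\in K$ and $j$, it is the old label together with $m_i$, which on the side of $i$ means $h_i(v_i,u_i)$. We verify (a)--(c) for $F$.

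A new tuple is matched exactly when $u$ is matched, $v$ is matched, and $m_i=h_i(v_i,u_i)$ for all $i\in K$. These are precisely the tuples that occur, so (a) holds.

If $j\in I$, then $F_I=E_I$ and $\tilde u_J=(u_J,v_J)$. Hence (b) and (c) for $I$ follow from the old stage. From now on, let $j\notin I$. Then $\tilde u_J$ determines, and is determined by, the pair $\big(u_J,g_I(v,u_I)\big)$.

For (b), let $(x,y)\in F_I$. Since $F_I\subseteq E_I$, the tuple $u_J$ has the same distribution on $x$ and on $y$. Condition on $u_J=c$. If $a$ is a possible value of $u_I$ on $x$, and $b$ is a possible value on $y$, then \eqref{eq:move} holds, so $a$ and $b$ are connected. By Theorem~\ref{thm:enc}, $g_I(v,a)$ and $g_I(v,b)$ have the same distribution. This proves (b).

For (c), suppose that two new tuples occur and agree on $J$. Let $u,u'\in\Omega$ be their old parts. Then $u_J=u_J'$, and the supports of $g_I(v,u_I)$ and $g_I(v,u'_I)$ meet. By Theorem~\ref{thm:enc}, a sequence of moves on subsets $I'\subseteq I$ leads from $u$ to $u'$. By \eqref{eq:context}, each move keeps the tuple in $\Omega$, and keeps its input in the same class of $F_{I'}\subseteq F_I$. Therefore $\xi(u)\,F_I\,\xi(u')$.
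\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Assume 1). Apply Lemma~\ref{lem:step} along the finite sequence of refinements from $E^0$ to $E^*$. This takes a finite expected number of steps, and the last stage realizes $E^*$. By (c) for $I=S\setminus\{i\}$, the state $u_i$ determines the class of $x$ in $E^*_{S\setminus\{i\}}$. It therefore determines $f_i(x)$, which party $i$ declares.

At any time, the view of a coalition $J$ is a function of its final states $u_J$ and of the variables $Z$ from the uses of Lemma~\ref{lem:sample}. These variables are independent of the final states, and their distribution does not depend on the input. Since $R_I\subseteq E_I^*$, property (b) shows that the protocol is $R$-private. So 2) holds.

Stopping a protocol after a fixed number of steps preserves privacy, so 2) implies 3) by Markov's inequality. Clearly 3) implies 4).

Finally, suppose that 1) fails. Then $f_i(x)\ne f_i(y)$ for some $i$ and some $(x,y)\in E^*_{S\setminus\{i\}}$. Consider a protocol with leakage $\delta$ and error $\epsilon$, and the event that party $i$ has declared $f_i(x)$ by step $t$. By Lemmas~\ref{lem:cut} and~\ref{lem:conv}, its probabilities on $x$ and on $y$ differ by at most $3^{Nt}\delta$. On $y$, its probability is at most $\epsilon$. If the protocol has $t$ steps, then its probability on $x$ is at least $1-\epsilon$, which proves the last assertion. If $\delta=0$, letting $t\to\infty$ gives $1-\epsilon\le\epsilon$ for a protocol of any length. So 4) fails.
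\end{IEEEproof}

\section{Proof of Theorem~\ref{thm:enc}}\label{app:enc}

We construct a finite group whose cosets serve as the keys and the messages. Two devices come from group theory. Extending a partially defined step to a permutation is modelled on the canonical completion of Haglund and Wise \cite{HW}. Groups in which generators can be deleted by a homomorphism are used to control intersections of cosets by Auinger, Bitterlich and Otto \cite{ABO}. We prove all the facts that we need.

Give each $\mU_i$ the structure of a cyclic group, written additively. A \emph{letter} is a quadruple $\lambda=(I,a,b,z)$ with $(I,a,b)\in\mM$ and $z\in\mU^I$. We call $I$ its \emph{support} and $z$ its \emph{tag}. Let $\Sigma$ be the finite set of letters. Let $p_\lambda$ be the permutation of $\mU^K$ that exchanges the values $z-a$ and $z-b$ on the coordinates in $I$, keeps the other coordinates, and fixes every tuple having neither value on $I$. Then $p_\lambda^2=1$, and letters with disjoint supports give commuting permutations. Permutations are composed from left to right.

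Consider the direct product of copies of the symmetric group on $\mU^K$, one for each subset $W\subseteq\Sigma$. Let $q_\lambda$ be the element whose $W$-component is $p_\lambda$ if $\lambda\in W$, and is $1$ otherwise. For $L\subseteq\Sigma$, let $Q_L$ be the subgroup generated by the $q_\lambda$ with $\lambda\in L$, and put $Q=Q_\Sigma$. Again $q_\lambda^2=1$, and generators with disjoint supports commute.

The map $\pi_L:(\gamma_W)_W\mapsto(\gamma_{W\cap L})_W$ is a homomorphism. It fixes $q_\lambda$ for $\lambda\in L$ and sends every other generator to $1$. So it fixes $Q_L$ pointwise and maps $Q_{L'}$ onto $Q_{L\cap L'}$. It follows that
\begin{equation}\label{eq:cap}
Q_L\cap Q_{L'}=Q_{L\cap L'}\quad\text{for all }L,L'\subseteq\Sigma.
\end{equation}

For $i\in K$, let $L_i$ be the set of letters whose support does not contain $i$. The next lemma shows that pairwise tests suffice to decide whether cosets of the $Q_{L_i}$ have a common element. This is what removes the need for a dealer.

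\begin{lemma}\label{lem:glue}
Let $\Sigma'\subseteq\Sigma$, and let $\gamma_i\in Q_{\Sigma'}$, $i\in K$, satisfy
\begin{equation}\label{eq:pair}
\gamma_i^{-1}\gamma_l\in Q_{L_i\cup L_l}\quad\text{for all }i,l\in K.
\end{equation}
Then the cosets $\gamma_iQ_{L_i}$, $i\in K$, have a common element in $Q_{\Sigma'}$.
\end{lemma}
\begin{IEEEproof}
We use induction on $|\Sigma'|$, the case $\Sigma'=\emptyset$ being trivial. Let $P\subseteq K$ be maximal such that the cosets with $i\in P$ have a common element $\gamma\in Q_{\Sigma'}$. For $i\in P$, replace $\gamma_i$ by $\gamma$. This changes no coset and preserves \eqref{eq:pair}. After multiplying all the $\gamma_i$ on the left by $\gamma^{-1}$, we may assume that $\gamma_i=1$ for $i\in P$. Suppose that $P\ne K$.

First assume that the support of some $\lambda\in\Sigma'$ contains both an $i\in P$ and an $l\notin P$. By \eqref{eq:pair}, $\gamma_l\in Q_{L_i\cup L_l}$. As $\lambda\notin L_i\cup L_l$, the homomorphism $\pi=\pi_{\Sigma\setminus\{\lambda\}}$ fixes $\gamma_l$. The elements $\pi(\gamma_n)$, $n\in K$, lie in $Q_{\Sigma'\setminus\{\lambda\}}$. They satisfy \eqref{eq:pair}, since $\pi$ maps each $Q_L$ into itself. By induction, the cosets $\pi(\gamma_n)Q_{L_n}$ have a common element in $Q_{\Sigma'\setminus\{\lambda\}}$. For $n\in P\cup\{l\}$ these are the original cosets, which contradicts the maximality of $P$.

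Otherwise, every letter of $\Sigma'$ has its support inside $P$ or inside $K\setminus P$, and generators of these two kinds commute. Take $l\notin P$ and write $\gamma_l=\alpha\beta$. Here $\alpha$ is a product of generators from $\Sigma'$ supported in $K\setminus P$, and $\beta$ is a product of generators from $\Sigma'$ supported in $P$. Then $\alpha\in Q_{L_i}$ for all $i\in P$, and $\alpha=\gamma_l\beta^{-1}\in\gamma_lQ_{L_l}$. This again contradicts maximality.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:enc}]
Let $\mV_i$ be the set of cosets $\gamma Q_{L_i}$ in $Q$, with labels
\[
\ell_{il}(\gamma Q_{L_i})=\gamma Q_{L_i\cup L_l}.
\]
For $\gamma\in Q$, the tuple $v(\gamma)=(\gamma Q_{L_i}:i\in K)$ is matched. By Lemma~\ref{lem:glue}, every matched tuple has this form. The element $\gamma$ is unique by \eqref{eq:cap}, because $\bigcap_{i\in K} L_i=\emptyset$. Hence a uniform matched tuple is $v(\gamma)$ for a uniform $\gamma\in Q$.

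Let $r(\gamma)\in\mU^K$ be the image of $0$ under the $\Sigma$-component of $\gamma$, so that $r(\gamma q_\lambda)=p_\lambda(r(\gamma))$. A letter in $L_i$ does not change the $i$th coordinate. Thus $r_i(\gamma)$ depends only on the key $\gamma Q_{L_i}$, and party $i$ can use it as a mask.

For $z_i\in\mU_i$, let $L_i(z_i)$ consist of $L_i$ and all letters whose support contains $i$ and whose tag has $i$th entry $z_i$. Define
\[
h_i(\gamma Q_{L_i},a_i)=\big(z_i,\ \gamma Q_{L_i(z_i)}\big),\qquad\text{where }z_i=a_i+r_i(\gamma).
\]
This is well defined because $L_i\subseteq L_i(z_i)$.

Suppose that $a,b\in\mU^I$ are connected. To prove that the two distributions are equal, it suffices to treat one move $(I',a',b')\in\mM$ with $I'\subseteq I$, where $a_{I'}=a'$, $b_{I'}=b'$, and $a$ and $b$ agree elsewhere. Define $\theta:Q\to Q$ by
\[
\theta(\gamma)=\gamma q_\lambda,\qquad\text{where }\lambda=\big(I',a',b',\,a'+r_{I'}(\gamma)\big).
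\]
Put $z=a+r_I(\gamma)$, so that the tag of $\lambda$ is $z_{I'}$. On $I'$, the permutation $p_\lambda$ changes $r(\gamma)$ from $z_{I'}-a'$ to $z_{I'}-b'$, and it changes nothing else. Hence
\begin{equation}\label{eq:mask}
b+r_I(\theta(\gamma))=z.
\end{equation}
By \eqref{eq:mask}, $\theta(\gamma)$ determines $\lambda$, and therefore $\gamma$. So $\theta$ is a bijection. Moreover, $\lambda\in L_i(z_i)$ for every $i\in I$, and $\lambda\in L_l$ for every $l\in K\setminus I$. Together with \eqref{eq:mask}, this gives
\[
g_I\big(v(\theta(\gamma)),b\big)=g_I\big(v(\gamma),a\big).
\]
Since $\theta(\gamma)$ is uniform when $\gamma$ is, the two distributions are equal.

Conversely, suppose that the supports meet, say $g_I(v(\gamma),a)=g_I(v(\gamma'),b)$. Then $a+r_I(\gamma)=b+r_I(\gamma')$. Call this tuple $z$. Equality of the cosets, together with \eqref{eq:cap}, gives $\gamma^{-1}\gamma'\in Q_L$, where
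\[
L=\bigcap_{i\in I}L_i(z_i)\ \cap\bigcap_{l\in K\setminus I}L_l .
\]
The set $L$ consists of the letters $(I',a',b',z_{I'})$ with $I'\subseteq I$. Write $\gamma'=\gamma q_{\lambda_1}\cdots q_{\lambda_n}$ with all $\lambda_k\in L$, and consider the tuples
\[
a^{(k)}=z-r_I(\gamma q_{\lambda_1}\cdots q_{\lambda_k}),\qquad 0\le k\le n.
\]
Then $a^{(0)}=a$ and $a^{(n)}=b$. If $\lambda_k=(I',a',b',z_{I'})$, then by the definition of $p_{\lambda_k}$, either $a^{(k)}=a^{(k-1)}$ or $a^{(k)}$ is obtained from $a^{(k-1)}$ by the move $(I',a',b')$. So $a$ and $b$ are connected.
\end{IEEEproof}

\end{document}
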